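\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{\indent\sc Theorem}[section]
\newtheorem{conj}[thm]{\indent\sc Conjecture}
\newtheorem{lem}[thm]{\indent\sc Lemma}
\newtheorem{cor}[thm]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\indent\sc Definition}
\newtheorem{rem}[thm]{\indent\sc Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}

\begin{document}
\baselineskip=16pt

\title[Wehrl entropy and contractive embeddings on the ball]
{On the Wehrl entropy and contractive embeddings on the complex unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lieb--Solovej conjecture on $L^p$ norms and Wehrl entropy for the unit ball of $\mathbb{C}^n$, in every dimension and for every scalar weight, and we determine all extremals. The sharp inequality holds for arbitrary logarithmically plurisubharmonic functions. We also prove it for the Hilbert spaces below the Hardy space, including the Drury--Arveson space. No isoperimetric inequality is used: we compare the second variation at a maximizer with the information given by its dilations.
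\end{abstract}

\maketitle

\section{Introduction}

This paper settles a conjecture on the extremal role of reproducing kernels on the unit ball $\B\subset\mathbb{C}^n$. Let $v$ be the normalized volume on $\B$ and $\sigma$ the normalized area on $\Sp=\partial\B$. For $\alpha>n$ put
$$
d\mu=\frac{dv}{(1-|z|^2)^{n+1}},\qquad
c_\alpha=\frac{(\alpha-1)\cdots(\alpha-n)}{n!},\qquad
d\nu_\alpha=c_\alpha(1-|z|^2)^{\alpha}\,d\mu .
$$
The measure $\mu$ is invariant under the automorphisms of $\B$, and $\nu_\alpha$ is a probability measure. For a Borel function $W\ge 0$ on $\B$ we write
$$
I_\alpha(W)=\int_\B W\,d\nu_\alpha\quad(\alpha>n),\qquad
I_n(W)=\sup_{0<t<1}\int_\Sp W(\sqrt t\,\zeta)\,d\sigma(\zeta).
$$
For holomorphic $f$, the quantity $\|f\|_{A^p_\alpha}=I_\alpha(|f|^p)^{1/p}$ is the weighted Bergman (quasi-)norm if $\alpha>n$, and the Hardy (quasi-)norm $\|f\|_{H^p}$ if $\alpha=n$.

For any $\alpha>0$, let $(\cH_\alpha,\|\cdot\|_\alpha)$ be the Hilbert space with reproducing kernel $(1-\ip zw)^{-\alpha}$. It equals $A^2_\alpha$ when $\alpha\ge n$. For $\alpha>n$ these spaces carry the scalar holomorphic discrete series of the universal cover of $SU(n,1)$. Let $k_w\in\cH_\alpha$ be the normalized kernel at $w$. A {\it state} is a positive operator $\rho$ of trace one, and a {\it coherent state} is the orthogonal projection onto a line $\mathbb{C}k_w$. For $\alpha>n$, the {\it Wehrl entropy} of $\rho$ is
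$$
S(\rho)=-c_\alpha\int_\B \ip{\rho k_z}{k_z}\log\ip{\rho k_z}{k_z}\,d\mu(z).
$$

\begin{conj}\label{conj}
Let $n\ge1$.
\begin{enumerate}
\item If $\alpha\ge n$, $p>0$ and $q>1$, then $\|f\|_{A^{qp}_{q\alpha}}\le\|f\|_{A^p_\alpha}$ for every holomorphic function $f$ on $\B$.
\item If $\alpha>n$, then the coherent states minimize the Wehrl entropy.
\end{enumerate}
\end{conj}

For the disc, these questions were raised by Lieb and Solovej \cite{LS21}, following Lieb's solution of Wehrl's conjecture \cite{Lieb78}. They arose independently in function theory \cite{BBHOP,BOSZ}. Conjecture \ref{conj} is their extension to the ball. The compact analogue, for projective space, is a theorem of Lieb and Solovej \cite{LS16}.

For even exponents one can expand a power of $f$ and apply the Cauchy--Schwarz inequality. This works in every dimension.

\begin{thm}[Burbea \cite{Bur}]
Let $\alpha>0$, and let $q\ge 2$ be an integer with $q\alpha\ge n$. Then $\|f\|_{A^{2q}_{q\alpha}}\le\|f\|_\alpha$ for all $f\in\cH_\alpha$.
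\end{thm}

Van Haastrecht and Zhang \cite{HZ} treat even exponents for more general holomorphic discrete series. For arbitrary exponents, the one-dimensional problem was solved by adapting the level set method of Nicola and Tilli \cite{NT}.

\begin{thm}
Let $n=1$.
\begin{enumerate}
\item {\rm (Kulikov \cite{Kul}; see also Frank \cite{Fra})} Conjecture \ref{conj} holds.
\item {\rm (Llinares \cite{Lli}; Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ})} If $0<\alpha<1$ and $q\alpha\ge1$, then $\|f\|_{A^{2q}_{q\alpha}}\le\|f\|_\alpha$.
\end{enumerate}
\end{thm}

Kulikov's argument rests on the isoperimetric inequality in the hyperbolic plane. For $n\ge2$ it calls for the isoperimetric inequality in complex hyperbolic space, and Li and Su \cite{LiSu} obtained contractive embeddings on the ball under an additional hypothesis of this kind. We are not aware of an earlier unconditional proof of Conjecture \ref{conj} for any $n\ge2$.

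Our first theorem gives part (1) of the conjecture on taking $U=|f|^p$. A function $U\ge0$ is called {\it log-psh} if $\log U$ is plurisubharmonic or $U\equiv0$.

\begin{thm}\label{main}
Let $\alpha\ge n$ and $q>1$. Every log-psh function $U$ on $\B$ with $I_\alpha(U)<\infty$ satisfies
$$
I_{q\alpha}(U^q)\le I_\alpha(U)^q .
$$
Equality holds if and only if $U(z)=c\,|1-\ip za|^{-2\alpha}$ for some $c\ge0$ and $a\in\B$.
\end{thm}

The case $\alpha=n$, $q=(n+1)/n$ reads $\int_\B U^{(n+1)/n}dv\le I_n(U)^{(n+1)/n}$. It extends Carleman's isoperimetric inequality to several variables.

When $\alpha<n$, the norm of $\cH_\alpha$ is of Sobolev type and is not an integral of $|f|^2$. The sharp inequality remains true. For $n\geq 2$ this range contains the Drury--Arveson space $\cH_1$.

\begin{thm}\label{main2}
Let $0<\alpha<n$, and let $q$ be a real number with $q\alpha\ge n$. Every $f\in\cH_\alpha$ satisfies
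$$
\|f\|_{A^{2q}_{q\alpha}}\le\|f\|_\alpha .
$$
Equality holds if and only if $f(z)=c\,(1-\ip za)^{-\alpha}$ for some $c\in\mathbb{C}$ and $a\in\B$.
\end{thm}

The third theorem is part (2) of the conjecture, together with uniqueness.

\begin{thm}\label{main3}
Let $\alpha>n$. Every state $\rho$ on $\cH_\alpha$ satisfies
$$
S(\rho)\ge\sum_{j=1}^n\frac{\alpha}{\alpha-j},
$$
with equality if and only if $\rho$ is a coherent state.
\end{thm}

Write $f=\sum_k f_k$ for the expansion into homogeneous polynomials, and put $(x)_k=x(x+1)\cdots(x+k-1)$. Then
\begin{equation}\label{norm}
\|f\|_\alpha^2=\sum_{k\ge0}\frac{(n)_k}{(\alpha)_k}\,\|f_k\|^2_{L^2(\sigma)} .
\end{equation}
So the Hardy endpoints of Theorems \ref{main} and \ref{main2} give sharp Hardy--Littlewood inequalities on the ball.

\begin{cor}
If $0<p\le2$, then every holomorphic function $f$ on $\B$ satisfies
$$
\sum_{k\ge0}\frac{(n)_k}{(2n/p)_k}\,\|f_k\|^2_{L^2(\sigma)}\le\|f\|_{H^p}^2 .
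$$
If $2\le p<\infty$, the reverse inequality holds.
\end{cor}

\begin{rem}
We move the center of mass of a maximizer to the origin and test its second variation with the coordinate functions. This device goes back to Hersch \cite{Her}. It was applied to sharp inequalities on spheres by Chang and Yang \cite{CY}, Branson, Fontana and Morpurgo \cite{BFM}, and Frank and Lieb \cite{FL}. On a sphere, the identity $\sum|z_j|^2=1$ closes the argument. Inside the ball the mean of $|z|^2$ is unknown, and the new step here is to bound it from below by applying the inequality, with its unknown best constant, to all dilations of the maximizer.
\end{rem}

\begin{rem}
For $n=1$, Kulikov's theorem covers every convex function of $|f|^p(1-|z|^2)^\alpha$. We treat powers and the entropy. We make no claim about general convex functionals, vector-valued weights, or domains of higher rank.
\end{rem}

Section 2 collects three elementary lemmas. Theorems \ref{main}, \ref{main2} and \ref{main3} are proved in Sections 3, 4 and 5 respectively.

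\section{Preliminary}

For $a\in\B$, let $\varphi_a$ be the standard involution of $\B$ exchanging $0$ and $a$. It is holomorphic near $\overline\B$, and by \cite[Theorem 2.2.2]{Rud}
\begin{equation}\label{mob}
1-\ip{\varphi_a(z)}{\varphi_a(w)}
=\frac{(1-|a|^2)(1-\ip zw)}{(1-\ip za)(1-\ip aw)}
\qquad(z,w\in\overline\B).
\end{equation}

\begin{dfn}
For a function $W$ on $\B$ and $0<t\le1$, the {\it dilation} of $W$ is $D_tW(z)=W(\sqrt t\,z)$. For Borel $W\ge0$ and $0<r<1$, the {\it spherical mean} is $M_W(r)=\int_\Sp W(\sqrt r\,\zeta)\,d\sigma(\zeta)$.
\end{dfn}

For $\alpha>n$, let $db_\alpha(r)=nc_\alpha r^{n-1}(1-r)^{\alpha-n-1}dr$ be the law of $|z|^2$ under $\nu_\alpha$. Then
\begin{equation}\label{polar}
I_\alpha(D_tW)=\int_0^1M_W(tr)\,db_\alpha(r),\qquad
\int_0^1r^k\,db_\alpha(r)=\frac{(n)_k}{(\alpha)_k}.
\end{equation}

The first part of the next lemma is Hardy's convexity theorem.

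\begin{lem}\label{means}
Let $U\not\equiv0$ be log-psh on $\B$.
\begin{enumerate}
\item The function $M_U$ is positive, continuous and nondecreasing, and $M_U\ge U(0)$. Moreover $\log M_U(r)$ is a convex function of $\log r$.
\item If $M_U$ is constant, then $U$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Since $U$ is subharmonic, $M_U$ is nondecreasing and at least $U(0)$. Since $U>0$ almost everywhere, $M_U$ is positive. For every real $c$, the function
$$
\lambda\longmapsto|\lambda|^{2c}M_U(|\lambda|^2)=\int_\Sp|\lambda|^{2c}U(\lambda\zeta)\,d\sigma(\zeta)
$$
is radial and subharmonic on the punctured unit disc. Hence $e^{cs}M_U(e^s)$ is convex in $s<0$ for every real $c$. This means that $\log M_U(e^s)$ is convex, and continuity follows.

If $M_U$ is constant, Jensen's formula shows that the Riesz measure of $U$ vanishes. Then $U$ is a positive harmonic function, and $0\le\Delta\log U=-|\nabla U|^2/U^2$.
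\end{proof}

The following identity is a form of the classical product rule for beta distributions. It expresses multiplication of the weight by $1-|z|^2$ as an average of dilations.

\begin{lem}\label{beta}
Let $\beta>n$, and let $W\ge0$ be a Borel function on $\B$. Then
$$
\int_\B(1-|z|^2)\,W\,d\nu_\beta=(\beta-n)\int_0^1I_\beta(D_tW)\,t^{\beta-1}\,dt .
$$
\end{lem}

\begin{proof}
By \eqref{polar}, each side is the integral of $M_W$ against a finite measure on $[0,1]$. On the left this measure is $(1-r)\,db_\beta(r)$. On the right it is the image of $(\beta-n)t^{\beta-1}dt\otimes db_\beta(r)$ under $(t,r)\mapsto tr$. Both have $k$-th moment
$$
\frac{(n)_k}{(\beta)_k}\cdot\frac{\beta-n}{\beta+k}
$$
for every $k\ge0$, so they coincide.
\end{proof}

Finally we need Hersch's normalization in the following form.

\begin{lem}\label{center}
Let $m$ be a probability measure on $\overline\B$ with no atoms on $\Sp$. There is $a\in\B$ such that $\int z\,d\bigl((\varphi_a)_*m\bigr)(z)=0$.
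\end{lem}

\begin{proof}
Consider the smooth function
$$
\Lambda_m(w)=\int\log\frac{|1-\ip zw|^2}{1-|w|^2}\,dm(z)\qquad(w\in\B).
$$
There is $\delta\in(0,1)$ such that $m\{z:|1-\ip zw|<\delta\}\le1/4$ for all $w\in\B$. Otherwise, passing to a convergent sequence of $w$'s as $\delta\to0$, we would find $w\in\overline\B$ with $m\{z:\ip zw=1\}\ge1/4$. But this set is empty or a single point of $\Sp$. Since $|1-\ip zw|\ge1-|w|$, we obtain
$$
\Lambda_m(w)\ge-\tfrac12\log(1-|w|)+2\log\delta-\log2 .
$$
So $\Lambda_m$ attains its minimum at some $a\in\B$.

Put $\widetilde m=(\varphi_a)_*m$. By \eqref{mob}, $\Lambda_{\widetilde m}(\varphi_a(w))-\Lambda_m(w)$ does not depend on $w$. Thus $\Lambda_{\widetilde m}$ has a minimum at $0$. Its differential there is $w\mapsto-2\operatorname{Re}\ip{\int z\,d\widetilde m}{w}$, which must vanish.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that the best constant is attained by some function $U$, which we may center. Two probability measures are attached to $U$: one proportional to $U\nu_\alpha$ and one proportional to $U^q\nu_{q\alpha}$. Small perturbations of $U$ show that the mean of $|z|^2$ for the second measure is at most $1/q$ times its mean for the first. The dilations of $U$ give the opposite inequality, strictly unless $U$ is constant.

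\subsection{Set up}
Until Subsection \ref{endpoint} we assume $\alpha>n$. Put $\beta=q\alpha$ and
$$
C=\sup\{I_\beta(U^q): U\text{ is log-psh},\ I_\alpha(U)=1\}.
$$
The function $U=1$ shows that $C\ge1$. To a log-psh function $U$ we associate $u(z)=U(z)(1-|z|^2)^\alpha$, so that
$$
I_\alpha(U)=c_\alpha\int_\B u\,d\mu,\qquad I_\beta(U^q)=c_\beta\int_\B u^q\,d\mu .
$$
For $a\in\B$ define the log-psh function
$$
T_aU(z)=U(\varphi_a(z))\left(\frac{1-|a|^2}{|1-\ip za|^2}\right)^{\alpha}.
$$
By \eqref{mob}, the function associated with $T_aU$ is $u\circ\varphi_a$. Hence $T_a$ is an involution that preserves both $I_\alpha(U)$ and $I_\beta(U^q)$.

Suppose $I_\alpha(U)=1$. By Lemma \ref{means} we have $u(a)=T_aU(0)\le I_\alpha(T_aU)=1$. Therefore
\begin{equation}\label{sup}
0\le u\le1,\qquad I_\beta(U^q)\le\frac{c_\beta}{c_\alpha}\,(\sup u)^{q-1}.
\end{equation}
In particular $C$ is finite.

\subsection{Existence of a maximizer}

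\begin{lem}\label{exist}
There is a log-psh function $U$ with $I_\alpha(U)=1$ and $I_\beta(U^q)=C$.
\end{lem}

\begin{proof}
We adapt the splitting argument of Lieb \cite{Lieb83}. Let $(U_k)$ be a maximizing sequence with $I_\alpha(U_k)=1$. By \eqref{sup}, after applying suitable maps $T_{a_k}$ we may assume that $U_k(0)\ge\delta$ for some fixed $\delta>0$. Also $U_k\le(1-|z|^2)^{-\alpha}$.

A sequence of plurisubharmonic functions on a domain that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function (see \cite[Theorem 3.2.12]{Hor}). The first case is excluded for $\log U_k$. So we may assume that $U_k\to U$ almost everywhere, with $U\not\equiv0$ log-psh. By Fatou's lemma, $s=I_\alpha(U)$ lies in $(0,1]$.

Fix an integer $N\ge1$. The functions $U_k$ are locally uniformly bounded, their masses are bounded, and $1-|z|^{2N}$ tends to $0$ at $\Sp$. Hence
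$$
\lim_k I_\alpha(|z|^{2N}U_k)=1-I_\alpha\bigl((1-|z|^{2N})U\b igr),
$$
and in the same way
$$
\lim_k I_\beta(|z|^{2Nq}U_k^q)=C-I_\beta\bigl((1-|z|^{2Nq})U^q\bigr).
$$
The function $|z|^{2N}U_k$ is log-psh, so the second limit is at most $C$ times the $q$-th power of the first. Letting $N\to\infty$ gives
$$
C-I_\beta(U^q)\le C(1-s)^q .
$$
Since $I_\beta(U^q)\le Cs^q$, we get $1\le s^q+(1-s)^q$. As $q>1$ and $s>0$, this forces $s=1$, and then $I_\beta(U^q)=C$.
\end{proof}

\subsection{Local variation}

\begin{lem}\label{local}
Let $U$ be log-psh with $I_\alpha(U)=1$ and $I_\beta(U^q)=C$. Put $m=U\nu_\alpha$ and $m'=C^{-1}U^q\nu_\beta$, and assume that $\int z\,dm'=0$. Then
$$
q\int|z|^2\,dm'\le\int|z|^2\,dm .
$$
\end{lem}

\begin{proof}
Let $x$ be one of the $2n$ real coordinates. For every real $s$ the function $e^{sx}U$ is log-psh. Hence the smooth function
$$
s\longmapsto\log\int e^{qsx}\,dm'-q\log\int e^{sx}\,dm
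$$
is nonpositive, and it vanishes at $s=0$. Its first derivative at $0$ gives $\int x\,dm=\int x\,dm'=0$. Its second derivative then gives $q^2\int x^2\,dm'\le q\int x^2\,dm$. We sum over $x$.
\end{proof}

\subsection{Global variation}
For a log-psh function $U$ with $I_\alpha(U)=1$, define
$$
A(t)=I_\alpha(D_tU)\quad(0<t\le1),\qquad J(U)=\int_0^1A(t)\,t^{\alpha-1}\,dt .
$$
In the next lemma $U$ need not be a maximizer.

\begin{lem}\label{global}
With this notation, $\alpha J(U)\le1$, and equality holds only if $U=1$. Moreover
\begin{align}
\int_\B(1-|z|^2)\,U\,d\nu_\alpha&=(\alpha-n)\,J(U),\label{g1}\\
\int_\B(1-|z|^2)\,U^q\,d\nu_\beta&\le C\Bigl(\alpha-\frac nq\Bigr)J(U).\label{g2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{polar} and Lemma \ref{means} (1), we have $A(t)\le A(1)=1$, so $\alpha J(U)\le1$. If equality holds, then $M_U(tr)=M_U(r)$ for almost all $(t,r)\in(0,1)^2$. By continuity $M_U$ is constant, and Lemma \ref{means} (2) gives $U=1$. Formula \eqref{g1} is Lemma \ref{beta}.

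The convexity in Lemma \ref{means} (1) gives
$$
M_U(tr)\le M_U(t^qr)^{1/q}\,M_U(r)^{1-1/q}.
$$
We integrate against $db_\alpha(r)$ and apply H\"older's inequality. Since $A(1)=1$, the result is $A(t)^q\le A(t^q)$. The function $D_tU$ is log-psh, so the definition of $C$ yields
$$
I_\beta(D_tU^q)\le C\,A(t)^q\le C\,A(t^q).
$$
Lemma \ref{beta} and the substitution $s=t^q$ now give
$$
\int_\B(1-|z|^2)\,U^q\,d\nu_\beta
\le C(\beta-n)\int_0^1A(t^q)\,t^{q\alpha-1}\,dt
=C\,\frac{\beta-n}{q}\,J(U),
$$
which is \eqref{g2}.
\end{proof}

We can now finish the proof for $\alpha>n$. Let $U$ be any maximizer with $I_\alpha(U)=1$; one exists by Lemma \ref{exist}. Replacing $U$ by $T_aU$ replaces $m'$ by $(\varphi_a)_*m'$. So by Lemma \ref{center} we may assume that $\int z\,dm'=0$. Write $J=J(U)$. Lemmas \ref{local} and \ref{global} give
\begin{align}\label{key}
\begin{split}
0&\ge q\int|z|^2\,dm'-\int|z|^2\,dm\\
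&\ge\bigl(q-(q\alpha-n)J\bigr)-\bigl(1-(\alpha-n)J\bigr)\\
&=(q-1)(1-\alpha J).
\end{split}
\end{align}
Thus $\alpha J\ge1$, and Lemma \ref{global} shows that $U=1$. It follows that $C=1$, and that the normalized maximizers are exactly the functions $T_a1$ with $a\in\B$. This is the assertion of the theorem.

\subsection{The Hardy endpoint}\label{endpoint}
Let $U$ be log-psh with $I_n(U)<\infty$. Take $0<t<1$ and $1<q'<q$. We apply the case already proved to $D_tU^{q'}$, with weight $q'n$ and exponent $q/q'$. Since spherical means are nondecreasing, we obtain
$$
I_{qn}(D_tU^q)\le I_{q'n}(D_tU^{q'})^{q/q'}\le M_{U^{q'}}(t)^{q/q'}.
$$
The function $U$ is bounded on the sphere $|z|^2=t$. Hence, as $q'\downarrow1$, the right side tends to $M_U(t)^q\le I_n(U)^q$. Letting $t\uparrow1$ and using monotone convergence in \eqref{polar}, we get $I_{qn}(U^q)\le I_n(U)^q$.

Suppose that equality holds. For $1<q'<q$, both inequalities in
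$$
I_{qn}(U^q)\le I_{q'n}(U^{q'})^{q/q'}\le I_n(U)^q
$$
are then equalities. The first shows that $U^{q'}$ is a multiple of $|1-\ip za|^{-2q'n}$ for some $a$. Conversely, $I_\gamma(|1-\ip za|^{-2\gamma})=(1-|a|^2)^{-\gamma}$ for all $\gamma\ge n$ by the reproducing property, so these functions give equality. Theorem \ref{main} is proved. \qed

\section{On weights below the Hardy space}

Throughout this section $0<\alpha<n$. We put $p=2q$ and $\beta=q\alpha$; note that $\beta\ge n$ implies $q>1$. For $f\in\cH_\alpha$ let $u=|f|^2(1-|z|^2)^\alpha$, so that $u\le\|f\|_\alpha^2$. Define
$$
\pi_af(z)=f(\varphi_a(z))\,\frac{(1-|a|^2)^{\alpha/2}}{(1-\ip za)^{\alpha}} .
$$
By \eqref{mob} this substitution preserves the reproducing kernel. So $\pi_a$ is a unitary involution of $\cH_\alpha$, and it replaces $u$ by $u\circ\varphi_a$.

The embedding with some constant is classical. We include the short proof.

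\begin{lem}\label{bounded}
If $\beta>n$, then $\cH_\alpha$ embeds continuously in $A^p_\beta$.
\end{lem}

\begin{proof}
The implicit constants below depend only on $n$, $\alpha$ and $p$. Put $\theta=\alpha/2-n/p=(\beta-n)/p>0$. For $j\ge0$ let
$$
P_j=\sum_{2^j\le k+1<2^{j+1}}f_k,\qquad e_j=\|P_j\|_\alpha .
$$
Since $(n)_k/(\alpha)_k\asymp(k+1)^{n-\alpha}$, formula \eqref{norm} gives
$$
\|D_rP_j\|_{L^2(\sigma)}\lesssim r^{(2^j-1)/2}\,2^{j(\alpha-n)/2}e_j\qquad(0<r<1).
$$
The holomorphic polynomials of degree less than $2^{j+1}$ form a unitarily invariant subspace of $L^2(\sigma)$ of dimension at most $2^{(j+1)n}$. Its elements therefore satisfy $\|P\|_{L^\infty(\sigma)}\le2^{(j+1)n/2}\|P\|_{L^2(\sigma)}$, and hence $\|P\|_{L^p(\sigma)}\lesssim2^{jn(1/2-1/p)}\|P\|_{L^2(\sigma)}$. For $i\ge0$ and $1-2^{-i}<r\le1-2^{-i-1}$ we conclude that
$$
M_{|f|^p}(r)^{1/p}\lesssim\sum_{j\ge0}2^{j\theta}\exp(-2^{j-i-2})\,e_j .
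$$
This interval has $b_\beta$-measure $\lesssim2^{-ip\theta}$. Thus
$$
I_\beta(|f|^p)\lesssim\sum_{i\ge0}\Bigl(\sum_{j\ge0}2^{(j-i)\theta}\exp(-2^{j-i-2})\,e_j\Bigr)^p
\lesssim\sum_{j\ge0}e_j^p\le\|f\|_\alpha^p ,
$$
where the middle step is Young's inequality for convolution on $\mathbb{Z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose first that $\beta>n$. Let $C$ be the supremum of $I_\beta(|f|^p)$ over $\|f\|_\alpha=1$. By Lemma \ref{bounded}, $1\le C<\infty$.

{\it Existence of a maximizer.}
Choose $q'$ with $n/\alpha<q'<q$. For $\|f\|_\alpha=1$, Lemma \ref{bounded} with exponent $2q'$ gives
$$
\int_\B u^q\,d\mu\le(\sup u)^{q-q'}\int_\B u^{q'}d\mu\lesssim(\sup u)^{q-q'}.
$$
After applying maps $\pi_{a_k}$, we may therefore assume that a normalized maximizing sequence $(g_k)$ satisfies $|g_k(0)|\ge\delta>0$. A subsequence converges weakly, hence pointwise, to some $f\ne0$. Put $s=\|f\|_\alpha^2$, so that $\|g_k-f\|_\alpha^2\to1-s$.

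The Brezis--Lieb lemma \cite{BL} says that $\|g_k\|_p^p-\|g_k-f\|_p^p\to\|f\|_p^p$ whenever a bounded sequence $(g_k)$ in $L^p$ converges to $f$ almost everywhere. In $L^p(\nu_\beta)$ it yields
$$
C=I_\beta(|f|^p)+\lim_kI_\beta(|g_k-f|^p)\le Cs^q+C(1-s)^q .
$$
So $s=1$ and $f$ is a maximizer.

{\it Local variation.}
Let $f$ be any maximizer with $\|f\|_\alpha=1$, and put $m'=C^{-1}|f|^p\nu_\beta$. By Lemma \ref{center}, after replacing $f$ by some $\pi_af$ we have $\int z\,dm'=0$. Put
$$
a_k=\|f_k\|_\alpha^2,\qquad J=\sum_{k\ge0}\frac{a_k}{k+\alpha}.
$$
Then $\sum a_k=1$. So $\alpha J\le1$, with equality only if $f$ is constant. Since $\sum_j|z_j|^2=1$ on $\Sp$, formula \eqref{norm} gives
\begin{equation}\label{mult}
\sum_{j=1}^n\|z_jf\|_\alpha^2=\sum_{k\ge0}\frac{k+n}{k+\alpha}\,a_k=1-(\alpha-n)J .
\end{equation}
In particular $z_jf\in\cH_\alpha$. By maximality, for $\varepsilon\in\mathbb{C}$ we have
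$$
\int|1+\varepsilon z_j|^{2q}\,dm'\le\|f+\varepsilon z_jf\|_\alpha^{2q},
$$
with equality at $\varepsilon=0$. The first order terms give $\ip{z_jf}{f}=\int z_j\,dm'=0$. So the right side equals $(1+|\varepsilon|^2\|z_jf\|_\alpha^2)^q$. The average of the left side over $\arg\varepsilon$ is $1+q^2|\varepsilon|^2\int|z_j|^2dm'+O(|\varepsilon|^4)$. Comparing the terms in $|\varepsilon|^2$, summing over $j$ and using \eqref{mult}, we find
\begin{equation}\label{local2}
q\int|z|^2\,dm'\le1-(\alpha-n)J .
\end{equation}

{\it Global variation.}
By the definition of $C$ and Jensen's inequality,
$$
I_\beta(|D_tf|^p)\le C\Bigl(\sum_ka_kt^k\Bigr)^q\le C\sum_ka_kt^{qk}.
$$
Lemma \ref{beta} therefore gives
$$
\int(1-|z|^2)\,dm'\le(\beta-n)\sum_k\frac{a_k}{qk+\beta}=\Bigl(\alpha-\frac nq\Bigr)J .
$$
Together with \eqref{local2}, this gives $(q-1)(1-\alpha J)\le0$, as in \eqref{key}. Hence $f$ is constant. So $C=1$, and the maximizers are exactly the unimodular multiples of the functions $\pi_a1$.

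{\it The case $\beta=n$.}
Let $f$ be a polynomial. We apply the inequality just proved with an exponent $q'>q$ and let $q'\downarrow q$. Then $\nu_{q'\alpha}\to\sigma$ weakly on $\overline\B$, and $|f|^{2q'}\to|f|^{2q}$ uniformly. Hence $\|f\|_{H^p}=\|f\|_{L^p(\sigma)}\le\|f\|_\alpha$. By density this holds on all of $\cH_\alpha$, with boundary values taken in $L^p(\sigma)$.

The change of variables formula on the sphere reads
$$
(\varphi_a)_*\sigma=\left(\frac{1-|a|^2}{|1-\ip\zeta a|^2}\right)^n\sigma .
$$
Since $p\alpha=2n$, it gives $|\pi_af|^p\sigma=(\varphi_a)_*(|f|^p\sigma)$, first for polynomials and then, by density, for all $f\in\cH_\alpha$. In particular the multiples of $\pi_a1$ give equality.

Conversely, suppose $\|f\|_{H^p}=\|f\|_\alpha=1$. The probability measure $m'=|f|^p\sigma$ has no atoms, so we can center it by Lemma \ref{center}. The proof of \eqref{local2} applies without change. As $|z|=1$ on the support of $m'$, it gives
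$$
\frac n\alpha=q\le1+(n-\alpha)J ,
$$
that is, $\alpha J\ge1$. So the centered function $f$ is constant.
\end{proof}

\section{On the Wehrl entropy}

Let $\alpha>n$, and put
$$
s_\alpha=\sum_{j=1}^n\frac{\alpha}{\alpha-j}=\frac{d}{dq}\Big|_{q=1}\log c_{q\alpha}.
$$
We prove a statement about log-psh functions that contains Theorem \ref{main3}.

\begin{thm}\label{entropy}
Let $U$ be log-psh with $I_\alpha(U)=1$, and put $u=U(1-|z|^2)^\alpha$. Then
$$
-c_\alpha\int_\B u\log u\,d\mu\ge s_\alpha ,
$$
with equality if and only if $U=T_a1$ for some $a\in\B$.
\end{thm}

\begin{proof}
Put $m=U\nu_\alpha=c_\alpha u\mu$. By \eqref{sup}, the quotient $(u^q-u)/(q-1)$ is nonpositive, and it decreases to $u\log u$ as $q\downarrow1$. So for every bounded Borel function $\chi\ge0$, monotone convergence gives
\begin{equation}\label{der}
\frac{d}{dq}\Big|_{q=1+}\int_\B\chi\,U^q\,d\nu_{q\alpha}=\int\chi\,(\log u+s_\alpha)\,dm\in[-\infty,\infty).
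\end{equation}
For $\chi=1$, Theorem \ref{main} shows that this derivative is nonpositive, and that it is zero when $U=T_a1$. This proves the inequality and the ``if'' part.

Now assume that equality holds. Then $\log u\in L^1(m)$ and $\int(\log u+s_\alpha)\,dm=0$. The entropy is invariant under $T_a$, so by Lemma \ref{center} we may assume that $\int z\,dm=0$.

Let $x$ be a real coordinate and put $Z(s)=\int e^{sx}dm$. The inequality, applied to $e^{sx}U/Z(s)$, says that
$$
\int e^{sx}(\log u+s_\alpha+sx)\,dm-Z(s)\log Z(s)\le0 .
$$
The left side is smooth in $s$ and vanishes at $s=0$. Its second derivative there is $\int x^2(\log u+s_\alpha)\,dm+\int x^2\,dm$, which is therefore nonpositive. Summing over $x$ and using \eqref{g1}, we obtain
\begin{equation}\label{e1}
\int(1-|z|^2)(\log u+s_\alpha)\,dm\ge\int|z|^2\,dm=1-(\alpha-n)J(U).
\end{equation}

By Theorem \ref{main}, inequality \eqref{g2} holds with $C=1$ for every $q>1$. By \eqref{g1} it is an equality at $q=1$. We differentiate it there, using \eqref{der} with $\chi=1-|z|^2$, and get
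\begin{equation}\label{e2}
\int(1-|z|^2)(\log u+s_\alpha)\,dm\le nJ(U).
\end{equation}
From \eqref{e1} and \eqref{e2} we have $\alpha J(U)\ge1$. Lemma \ref{global} gives $U=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $(g_j)$ be an orthonormal basis of eigenvectors of $\rho$, with eigenvalues $\lambda_j$. The series $U=\sum_j\lambda_j|g_j|^2$ converges locally uniformly. So $U$ is log-psh, $I_\alpha(U)=1$, and $u(z)=\ip{\rho k_z}{k_z}$. Theorem \ref{entropy} gives $S(\rho)\ge s_\alpha$.

If equality holds, then $U=T_a1$ for some $a$, so $\ip{\rho k_a}{k_a}=u(a)=1$. A positive operator of trace one with this property is the projection onto $\mathbb{C}k_a$. Conversely, this projection has $U=|k_a|^2=T_a1$, so it gives equality.
\end{proof}

\end{document}
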